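\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb N}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\lra}{\longrightarrow}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\nvol}{\widehat{\operatorname{vol}}}
\newcommand{\Fvol}{\operatorname{Fvol}}
\newcommand{\fpt}{\operatorname{fpt}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
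\newcommand{\dv}{\operatorname{div}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}

\begin{document}

\title[$F$-signature of threefolds]{Splitting ideals, rank two bundles and the $F$-signature of threefold singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Zhuang's conjecture on the $F$-signature in dimension three. In large characteristic the $F$-signature of a klt threefold singularity is, up to an arbitrarily small error, at least its normalized volume divided by $27$. The constant is optimal. The proof bounds the Hilbert functions of the splitting ideals of a graded ring in every degree.
\end{abstract}

\maketitle

\section*{Introduction}

This paper establishes a sharp lower bound for the $F$-signature of a three-dimensional singularity in terms of its normalized volume. Let $(R,\Delta)$ be a local pair of dimension $d$ and characteristic $p$ with perfect residue field. For a power $q$ of $p$ let $F_q$ be the corresponding Frobenius map. The splitting ideal $I_q$ consists of the elements which are sent to the maximal ideal by every $R$-linear map $F_{q*}R(\lceil (q-1)\Delta\rceil)\to R$. The $F$-signature is
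$$ s(R,\Delta)=\lim_{q\to\infty}\ell(R/I_q)/q^d , $$
see \cite{BST}. In characteristic zero, the normalized volume of a klt singularity $x\in(X,\Delta)$ was defined by Li \cite{Li18} as
$$ \nvol(x,X,\Delta)=\inf_v A_{X,\Delta}(v)^d\,\vol(v), $$
where $v$ runs through the valuations centered at $x$ and $A_{X,\Delta}$ is the log discrepancy. For a quotient singularity by a small group $G$ of order prime to $p$, both $s$ and $\nvol/d^d$ are equal to $1/|G|$.

Carvajal-Rojas, Schwede and Tucker \cite[Question 5.9]{CST} asked whether the $F$-signatures of the reductions $(R_p,\Delta_p)$ of a klt singularity stay away from zero. Liu and Pande \cite[Question 7.2]{LP} asked for a lower bound in terms of $\nvol$. Zhuang \cite[Conjecture 6.15]{Zh} predicts the optimal one,
$$ \liminf_{p\to\infty}\, s(R_p,\Delta_p)\ \geq\ \frac{\nvol(x,X,\Delta)}{d^d}. $$
The closest result is due to Trung and Truong \cite{TT}, whose introduction also reviews the recent work on uniform positivity. They prove the conjecture of Li, Liu and Xu \cite{LLX} that the Frobenius volume
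$$ \Fvol(R,\Delta)=\inf_{\fa}\ \mult(\fa)\,\fpt(\fa)^d $$
of the reductions converges to $\nvol$. Here $\fa$ runs through the ideals primary to the maximal ideal, and $\fpt$ is the $F$-pure threshold with respect to $(R,\Delta)$. They deduce the lower bound $\nvol/(d!\,d^d)$, which is $\nvol/162$ for threefolds. The factor $d!$ is lost in comparing multiplicities with colengths.

We prove the conjectured bound $\nvol/27$ for all three-dimensional klt pairs with rational boundary (Theorem \ref{main}). We make no claim about $d\geq4$, nor about the existence of the limit.

In sections 1--5 we work with a graded ring of positive characteristic whose grading nearly computes the Frobenius volume. The rescaled Hilbert functions of $R/I_q$ converge to a function $f$ on $[0,1]$. We show in Theorem \ref{density} that $f$ lies, up to a small error, above the corresponding function of the polynomial ring,
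$$ \beta(t)=\tfrac12t^2-\tfrac32\big(t-\tfrac13\big)_+^2\quad(0\le t\le\tfrac12),\qquad \beta(1-t)=\beta(t), $$
where $x_+=\max(x,0)$. The integral of $\beta$ is $1/27$. Near a point where $\beta-f$ has a positive maximum, the elements of $I_q$ have so many syzygies of low degree that they define a sheaf of rank at most two (section 3). Such a sheaf forces the Frobenius trace to vanish on all sections which vanish along a certain divisor (section 4). This divisor turns out to be smaller than the Frobenius volume permits (sections 2 and 5). In section 6 we pass to arbitrary singularities, using stable degeneration and the theorem of Trung and Truong.

Several of the ideas have predecessors. The function $f$ is analogous to Trivedi's Hilbert--Kunz density function \cite{Tr}, and its symmetry was exploited by Pande \cite{Pa}. Section 2 is a Frobenius version of Li's computation of the derivative of the normalized volume \cite{Li17}. The principle that slow growth of a Hilbert function comes from a subscheme is familiar from \cite{BGM} and, for Gorenstein algebras, from \cite{IK}. Asymptotic dimensions of spaces of sections on surfaces are expressed by second Chern characters in \cite{LR}.

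\section{The splitting ideals of a graded threefold}

In sections 1--5, $k$ is an algebraically closed field of characteristic $p$, and $R$ is a three-dimensional normal positively graded $k$-domain of finite type with $R_0=k$. We rescale the grading so that the degrees generate the group $\frac1r\mathbb Z$ and the subring $A=\bigoplus_{m\in\NN}R_m$ is generated by $R_1$.

Let $\Delta$ be an effective homogeneous $\QQ$-divisor such that $(R,\Delta)$ is strongly $F$-regular. We assume that there are a power $q_0$ of $p$ and a rational number $a>0$ with the following properties. The number $(q_0-1)a$ and the divisor $(q_0-1)\Delta$ are integral, and the $F_{q_0*}R$-module $\Hom(F_{q_0*}R((q_0-1)\Delta),R)$ is generated by a map $\Phi$ which sends degree $q_0l+(q_0-1)a$ to degree $l$.

The letters $q,Q$ denote powers of $q_0$. We write $\Phi_q$ for the iterate of $\Phi$ of level $q$ and put $N_q=(q-1)a$. The iterates again generate the corresponding modules of maps \cite{Sch}. Hence
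$$ (I_q)_l=\{z\in R_l:\ \Phi_q(zR_{N_q-l})=0\}, $$
and the pieces of $R/I_q$ of degrees $l$ and $N_q-l$ are dual to each other. We regard $\Phi_q:R_{N_q}\to k$ as a nonzero linear form by raising its values to the $q$-th power.

Let $X=\Proj A$, let $L$ be the hyperplane class and $e=(L.L)$. Then $\dim R_l=el^2/2+O(l)$. The number
$$ V=r\,e\,a^3 $$
is the normalized volume of the degree valuation.

The ring $A$ is a direct summand of $R$ and so is strongly $F$-regular. In particular it is Cohen--Macaulay with negative $a$-invariant, and $X$ has rational singularities \cite{Sm}. By a \emph{resolution} we mean a birational morphism $\pi:Y\to X$ from a smooth projective surface. Writing $L$ also for $\pi^*L$, we have
\begin{equation}\label{van}
H^0(Y,mL)=R_m,\qquad H^1(Y,mL)=H^2(Y,mL)=0\qquad(m\in\NN).
\end{equation}

\begin{lemma}\label{frob}
We have $I_q^{[Q]}\subseteq I_{qQ}$. If $U\subseteq R_m$ is a subspace and $l\geq2$ is an integer, then the products $u^Qz$ with $u\in U$, $z\in R_{Ql}$ span a space of dimension at least $Q^2\dim U$.
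\end{lemma}
\proof
The inclusion follows from $\Phi_{qQ}(u^Qz)=\Phi_q(u\,\Phi_Q(z))$. Choose $x_0,x_1,x_2\in R_1$ such that $x_1/x_0,x_2/x_0$ is a separating transcendence basis of $k(X)$. The elements $x_0^{Ql-\alpha_1-\alpha_2}x_1^{\alpha_1}x_2^{\alpha_2}$ with $0\le\alpha_1,\alpha_2<Q$ are linearly independent over $k(X)^Q$. This gives the second statement.
\qed

\begin{proposition}\label{limit}
The functions
$$ i_q(t)=\frac{\dim (I_q)_{\lfloor tqa\rfloor}}{e(qa)^2} $$
converge uniformly on $[0,1]$ to a non-decreasing function $i$. The function $f(t)=t^2/2-i(t)$ is $1$-Lipschitz and satisfies
$$ f(1-t)=f(t),\qquad s(R,\Delta)=V\int_0^1f(t)\,dt . $$
\end{proposition}
\proof
Put $g(l)=\dim(R/I_q)_l$. For $0\neq z\in R_h$ we have $g(l+h)\le g(l)+\dim(R/zR)_{l+h}$. Together with $g(l)=g(N_q-l)$ this gives $|g(l+h)-g(l)|=O(q)$ for fixed $h$, and $|g(m+1)-g(m)|\le eqa+O(1)$ for integers $m$. So the functions $t^2/2-i_q(t)$ are $1$-Lipschitz and symmetric, up to an error $O(1/q)$.

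Lemma \ref{frob} now yields $i_{qQ}\geq i_q-O(1/q)$, uniformly in $Q$. This implies the uniform convergence. Each $i_q$ is non-decreasing because $R$ is a domain. The formula for $s(R,\Delta)$ follows by summing $g$ over the $r$ classes of degrees modulo $\mathbb Z$.
\qed

\section{Divisors which carry the Frobenius trace}

In sections 2--4 we fix $0<\varepsilon\le10^{-4}$ and assume that
\begin{equation}\label{hyp}
\Fvol(R,\Delta)\geq(1-\varepsilon)V .
\end{equation}
We put $\theta=(1+4\sqrt\varepsilon)^5$, so that $\theta<4/3$.

For $\RR$-divisors on a resolution $Y$ we use the normalized intersection product $D\cdot D'=(D.D')/e$. Thus $L^2=1$. By the Hodge index theorem the form
$$ \langle D,D'\rangle=(D\cdot L)(D'\cdot L)-D\cdot D' $$
is positive semidefinite. Its seminorm is denoted by $\|D\|$.

We say that an effective $\RR$-divisor $G$ on $Y$ \emph{carries} $\Phi$ if, for infinitely many $q$, the form $\Phi_q$ vanishes on $H^0(Y,N_qL-\lceil qaG\rceil)$. Such a divisor is nonzero.

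\begin{proposition}\label{carry}
Suppose that $G$ carries $\Phi$, and put $\delta=G\cdot L$ and $n=\|G\|$. Then
$$ \delta+2n\le3\theta(\delta+n)^2\qquad\text{and}\qquad \delta+n\geq\frac1{3\theta}. $$
\end{proposition}
\proof
For $0\neq z\in R_l$ let $\dv z=\frac1r\dv(z^r)$, a $\QQ$-divisor on $Y$. Let $\ord z$ be the largest $x$ with $\dv z\geq xG$. Let $o_q$ be the maximum of $\ord z$ over all $z\in R_{N_q}$ with $\Phi_q(z)\neq0$. If $\Phi_Q(z')=1$, then $\Phi_{qQ}(z^Qz')=\Phi_q(z)$. Hence $o_{qQ}\geq Qo_q$. By assumption $o_q\le qa$ for infinitely many $q$, and therefore for all $q$.

Put $\tau=\sqrt\varepsilon$. Let $\fa_m$ be spanned by the homogeneous elements with $\deg z+\tau\ord z\geq m$. This is a graded family of $R_+$-primary ideals. If $\fa_m^h\not\subseteq I_q$, then $\fa_{mh}$ contains some $z\in R_{N_q}$ with $\Phi_q(z)\neq0$, so $mh\le(1+\tau)qa$. It follows that $\fpt(\fa_m)\le(1+\tau)a/m$.

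Let $\phi(x)=\vol(L-xG)/e$. If $l/m\to y\in(0,1)$, then the lower limit of $\dim(\fa_m)_l/\dim R_l$ is at least $\phi((1-y)/(\tau y))$. For integral $l$ this follows from the definition and continuity of the volume. For the other $l$ we multiply by fixed elements of suitable degrees. Multiplicities and colengths of a graded family agree asymptotically \cite{Cu}, so
\begin{align*}
\lim_{m}\frac{\mult(\fa_m)}{m^3}=\lim_m\frac{6\,\ell(R/\fa_m)}{m^3}
&\le re\int_0^13y^2\Big(1-\phi\Big(\frac{1-y}{\tau y}\Big)\Big)dy\\
&=re\Big(1-3\tau\int_0^\infty\frac{\phi(x)\,dx}{(1+\tau x)^4}\Big).
\end{align*}
Now \eqref{hyp} gives
$$ 3\tau\int_0^\infty\frac{\phi(x)\,dx}{(1+\tau x)^4}\le1-\frac{1-\tau^2}{(1+\tau)^3}\le3\tau+\tau^2, $$
and hence $\int_0^4\phi\le\theta$.

Since $G$ is effective and nonzero, $\delta+n>0$. Put $x_0=1/(\delta+n)$. For $0\le x<x_0$, Riemann--Roch yields
$$ \phi(x)\geq(L-xG)^2=(1-\delta x)^2-n^2x^2\geq(1-x/x_0)^2 . $$
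As $\theta<4/3$, we must have $x_0<4$. The integral of $(1-\delta x)^2-n^2x^2$ over $[0,x_0]$ equals $(\delta+2n)/(3(\delta+n)^2)$. This proves the first inequality, and the second follows from it.
\qed

\medskip
The next statement is a form of the bound for the Frobenius alpha invariant in \cite[Theorem C]{TT}.

\begin{corollary}\label{alpha}
We have $i(t)=0$ for $t<1/(3\theta)$, and $i(1/3)\le\theta-1$.
\end{corollary}
\proof
Let $0\neq z\in(I_q)_m$ with $m\in\NN$. Since $z^Q\in I_{qQ}$ for all $Q$, the divisor $\dv(z)/(qa)$ carries $\Phi$. It has $\delta=m/(qa)$ and $n=0$, so $m/(qa)\geq1/(3\theta)$. The second claim holds because $i$ is $2$-Lipschitz.
\qed

\section{Syzygies of low degree}

Let $S=k[x,y,z]\subseteq A$ be a Noether normalization by linear forms. Then $A$ is a free $S$-module of rank $e$, with a basis in degrees at most $2$. We fix $q$ and write $N=N_q$, $J=I_q\cap A$ and
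$$ \rho_m=\dim J_m-2\dim J_{m-1}+\dim J_{m-2}. $$
Let $0\to T_2\to T_1\to T_0\to J\to0$ be the minimal graded free resolution over $S$. Let $T_h^{\le m}\subseteq T_h$ be the summand generated in degrees at most $m$, and let $J^{(m)}$ be the cokernel of $T_1^{\le m}\to T_0^{\le m}$. The map $J^{(m)}\to J$ is bijective in degrees at most $m$.

\begin{lemma}\label{trunc}
Suppose that $J_j\neq0$ and $m\le N-j$. Then the following hold.
\begin{itemize}
\item[(i)] The module $J^{(m)}$ has projective dimension at most one. Hence it is the module of twisted global sections of its sheaf on $\PP^2$.
\item[(ii)] For general coordinates in $S$ we have $\rho_m=\dim(J/(x,y)J)_m$. In particular $\rho_m\geq0$, and $J$ has at most $\rho_m$ minimal $S$-generators of degree $m$.
\end{itemize}
\end{lemma}
\proof
The algebra $A/J$ is Gorenstein with socle degree $N$. By local duality the cokernel of $T_1^\vee\to T_2^\vee$ is
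$$ \Ext^3_S(A/J,S)\cong(A/J)(N+3). $$
The module $T_2^\vee$ is a minimal free cover of it, and $A(N+3)$ is another free cover. So there is a surjection $A(N+3)\to T_2^\vee$ which maps $J(N+3)$ into the image of $T_1^\vee$.

Take $0\neq g\in J_j$. The submodule $gA(N+3)$ has full rank and is generated in degrees at most $j-N-1<-m$. Hence $(T_1/T_1^{\le m})^\vee\to T_2^\vee$ is generically surjective. This means that $T_2\cap T_1^{\le m}=0$. So $T_1^{\le m}\to T_0^{\le m}$ is injective, which proves (i).

The resolution in (i) shows that $\rho_m=\rk T_0^{\le m}-\rk T_1^{\le m}$. The space $(J/(x,y)J)_m$ is the cokernel of the matrix of $T_1^{\le m}\to T_0^{\le m}$ evaluated at $(0:0:1)$. For general coordinates this matrix is injective, and (ii) follows.
\qed

\begin{proposition}\label{sheaf}
Let $b\in\NN$, $j'=j+b+2$, and suppose that
$$ J_j\neq0,\qquad j+j'+2\le N,\qquad \rho_{j+2}<3e,\qquad\rho_{j+1}+\rho_{j+2}\le b . $$
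Then there are a coherent sheaf $\cE$ of rank two on $X$ and a map $\varphi:\cE\to\cO_X$ with the following properties.
\begin{itemize}
\item[(i)] There is a presentation $\bigoplus\cO_X(-j')\to\bigoplus\cO_X(-j)\to\cE\to0$, and the images of the generators under $\varphi$ span $J_j$.
\item[(ii)] We have $\varphi(H^0(X,\cE(m)))\subseteq J_m$ for all $m$.
\item[(iii)] The degree of $\cE(j')/\mathrm{torsion}$ with respect to $L$ is at most
$$ \dim J_{j+2}-\dim J_{j+1}+O(1), $$
where the constant depends only on $A$ and $b$.
\end{itemize}
\end{proposition}
\proof
Let $E$ be the quotient of $A\otimes_kJ_j$ by the $A$-submodule generated by the syzygies of degree at most $j'$, that is, by the kernel of $A\otimes_kJ_j\to J$ in these degrees. Its sheaf has a presentation as in (i). We first bound its rank.

Let $T$ be the free $S$-module on the minimal $S$-generators of $J$ of degrees $j+1$ and $j+2$. By Lemma \ref{trunc} its rank is at most $b$. The $S$-module $(A\otimes J_j)\oplus T$ is generated in degrees $j,j+1,j+2$ and maps onto $J$ in these degrees. Let $U$ be the $S$-submodule generated by the kernel in these degrees, and let $M$ be the quotient by $U$. Then
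$$ \rk_SM\le\dim(M/(x,y)M)_{j+2}=\rho_{j+2}<3e . $$

The projection $U\to T$ is given on generators by a matrix of rank at most $b$ whose entries have degree at most one. By Cramer's rule its kernel $U_0=U\cap(A\otimes J_j)$ is generically spanned by elements of degree at most $j+2+b=j'$. These elements vanish in $E$. Hence $E/\mathrm{torsion}$ is a quotient of the submodule $M_0=(A\otimes J_j)/U_0$ of $M$. As $\rk_SE=e\cdot\rk_AE$, we conclude that $\rk_AE$ is $1$ or $2$.

Over $S$ the module $E$ has generators and relations in degrees at most $j'+2$. So $E\to J$ factors through $J^{(j'+2)}$, and (ii) follows from Lemma \ref{trunc}(i).

For (iii) we use first Chern classes of the associated sheaves on $\PP^2$. The module $M$ has generators and relations in degrees at most $j+2$. So $(M/xM)_{j+2}$ surjects onto the sections of $\widetilde M(j+2)$ on the general line $x=0$. This gives
$$ c_1(\widetilde M(j+2))\le\dim J_{j+2}-\dim J_{j+1}. $$
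Both $M/M_0$ and the kernel of $M_0\to E/\mathrm{torsion}$ are generically generated in degrees at most $j'+2$. After twisting by $j'+2$ they have $c_1\geq0$. Hence, after this twist, $c_1$ of $E/\mathrm{torsion}$ is at most that of $M$. By Riemann--Roch on a hyperplane section, the degree on $X$ and the first Chern class on $\PP^2$ differ by a bounded amount. This proves (iii).

If $E$ has rank two we take $\cE=\widetilde E$. Otherwise we add a summand $\cO_X(-j)$ on which $\varphi$ is zero.
\qed

\section{The divisor attached to a sheaf of rank two}

In this section $\cE$, $j$ and $j'$ are as in Proposition \ref{sheaf}. We put
$$ t=\frac{j'}{qa},\qquad \iota=\frac{\dim J_j}{e(qa)^2}, $$
and we assume that $t<1/2$. Choose a resolution $\pi:Y\to X$ on which $\cV=\pi^*\cE/\mathrm{torsion}$ is locally free and the image of $\pi^*\varphi$ is invertible. We get an exact sequence
$$ 0\lra\cO_Y(D_0)\lra\cV\lra\cO_Y(-B_0)\lra0, $$
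where $B_0$ is the fixed divisor of $J_j$. Put $B=B_0/(qa)$ and $D=D_0/(qa)$. Since $\cV(j'L)$ is globally generated, the classes $tL-B$ and $2tL+D-B$ are nef.

Let $\cE_Q=F_Q^*\pi^*\cE$, and let $\cK_Q$ be the kernel of the induced surjection $\varphi_Q:\cE_Q\to\cO_Y(-QB_0)$. Let $\cT_Q$ be the torsion subsheaf of $\cE_Q$. The Frobenius map of $Y$ is flat, so $\cE_Q/\cT_Q=F_Q^*\cV$ and $\cK_Q/\cT_Q=\cO_Y(QD_0)$. We abbreviate
$$ N'=N_{qQ}=QN+N_Q,\qquad W=\omega_Y(-N'L). $$

\begin{lemma}\label{pull}
We have $H^1(Y,\cE_Q(mL))=0$ for $m\geq Qj'$. The form $\Phi_{qQ}$ vanishes on the image of $H^0(Y,\cE_Q(N'L))$.
\end{lemma}
\proof
The sheaf $\cE_Q$ is a quotient of $\bigoplus\cO_Y(-QjL)$ by a quotient of $\bigoplus\cO_Y(-Qj'L)$. So the first claim follows from \eqref{van}.

Since $R^1\pi_*\cO_Y=0$, the same presentation shows that $F_Q^*\cE\to\pi_*\cE_Q$ is surjective. Its kernel has finite support. Hence every section of $\cE_Q(N'L)$ comes from
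$$ H^0(X,(F_Q^*\cE)(N'))=H^0(X,\cE(N)\otimes F_{Q*}\cO_X(N_Q)). $$
The map $\Phi_Q:F_{Q*}\cO_X(N_Q)\to\cO_X$ sends this space to $H^0(X,\cE(N))$, compatibly with $\varphi$. The second claim now follows from Proposition \ref{sheaf}(ii) and $\Phi_{qQ}=\Phi_q\circ\Phi_Q$.
\qed

\medskip
By this lemma the restriction of $\Phi_{qQ}$ to $H^0(N'L-QB_0)$ is a linear form on the quotient $H^1(\cK_Q(N'L))$. By Serre duality it is a class
$$ \xi\in\Ext^1(\cK_Q,W). $$
If $\xi$ maps to zero in $\Ext^1(\cK_Q,W(Z))$ for an effective divisor $Z$, then $\Phi_{qQ}$ vanishes on $H^0(N'L-QB_0-Z)$.

\begin{lemma}\label{torsion}
There are a divisor $C_Q$ with $0\le C_Q\le QB_0$ and a subsheaf $\cT'_Q\subseteq\cT_Q$ with the following properties.
\begin{itemize}
\item[(i)] The class $\xi$ comes from $\Ext^1(\cK_Q/\cT'_Q,W)$.
\item[(ii)] The sheaf $\cT_Q/\cT'_Q$ embeds with finite colength in $W(C_Q)/W$.
\item[(iii)] The image of $\xi$ in $\Ext^1(\cK_Q,W(C_Q))$ comes from a class in $\Ext^1(\cO_Y(QD_0),W(C_Q))$.
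\end{itemize}
\end{lemma}
\proof
Let $0\to W\to\widetilde\cK\to\cK_Q\to0$ be the extension given by $\xi$, and let $\widetilde W$ be the preimage of $\cT_Q$. It has rank one, so its double dual is $W(C_Q)$ for an effective divisor $C_Q$. Let $\cT'_Q$ be the image of the torsion of $\widetilde\cK$, which is also the torsion of $\widetilde W$. Dividing by this torsion gives (i) and (ii). The map $\widetilde W\to W(C_Q)$ extends the inclusion of $W$. So the push-out of the extension to $W(C_Q)$ splits over $\cT_Q$, which gives (iii).

It remains to bound $C_Q$. Let $0\neq v\in J_j$ and $g=v^Q$, and lift $g$ to a section $\tilde g$ of $\cE_Q(QjL)$. The Koszul map
$$ \cE_Q(-QjL)\lra\cK_Q,\qquad \sigma\longmapsto g\sigma-\varphi_Q(\sigma)\tilde g, $$
restricts to multiplication by $g$ on $\cK_Q(-QjL)$. Therefore
$$ g:H^1(\cK_Q((N'-Qj)L))\lra H^1(\cK_Q(N'L)) $$
factors through $H^1(\cE_Q((N'-Qj)L))$. This group is zero because $N'-Qj\geq Qj'$. By duality, $\xi$ maps to zero in $\Ext^1(\cK_Q,W(\dv g))$. So the inclusion $W\subseteq W(\dv g)$ extends to $\widetilde\cK$, which forces $C_Q\le\dv g$. Letting $v$ vary, we get $C_Q\le QB_0$.
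\qed

\begin{proposition}\label{numbers}
There are real numbers $y,\lambda,c,\nu,n\geq0$ which satisfy the following conditions, where $w=y-\lambda$ and $\delta=t-y+c+\nu$.
\begin{itemize}
\item[(i)] $c+\nu\le t-y$.
\item[(ii)] $\delta+2n\le3\theta(\delta+n)^2$ and $\delta+n\geq1/(3\theta)$.
\item[(iii)] $2\iota\le y^2$ and $2\iota\le\Psi$, where
\begin{equation}\label{psi}
\Psi=y^2+w^2+c^2-2c(1-t)-2\nu(1-t-w-c-\nu)-\tfrac12n^2 .
\end{equation}
\item[(iv)] $\lambda\le(\dim J_{j+2}-\dim J_{j+1})/(eqa)+O(1/q)$.
\item[(v)] $i(t')\geq\iota-(t-t')(\lambda+c)$ for $0\le t'\le t$.
\end{itemize}
\end{proposition}
\proof
Along a subsequence of the $Q$, the divisors $C_Q/(Qqa)$ converge to an $\RR$-divisor $C$ with $0\le C\le B$. We keep to this subsequence. We have
$$ L+D-C=(1-2t)L+(2tL+D-B)+(B-C). $$
The sum of the first two terms is big and nef, and the last term is effective. So there is a Zariski decomposition (see \cite{Na} for real coefficients)
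$$ L+D-C=P+Z, $$
with $P$ big and nef, $P\cdot Z=0$ and $0\le Z\le B-C$. We put $G=B+C+Z$ and
\begin{gather*}
y=(tL-B)\cdot L,\qquad \lambda=(2tL+D-B)\cdot L,\\
c=C\cdot L,\qquad \nu=Z\cdot L,\qquad n=\|G\|.
\end{gather*}
Then $G\cdot L=\delta$, $(tL+D)\cdot L=-w$ and $P\cdot L=1-t-w-c-\nu$. Condition (i) follows from $C+Z\le B$, and (iv) is Proposition \ref{sheaf}(iii).

(ii) By Kodaira's lemma there is an effective $\RR$-divisor $\Gamma$, whose support contains that of $B$, such that $P-\Gamma$ is ample. Fix $0<\kappa<1$ and put $Z_Q=\lceil Qqa(C+Z+\kappa\Gamma)\rceil$. For large $Q$ we have $Z_Q\geq C_Q$. The divisor $N'L+QD_0-Z_Q$ differs from $Qqa(P-\kappa\Gamma)$ by a bounded amount. By Fujita's vanishing theorem its $H^1$ is zero for large $Q$. Hence $\Ext^1(\cO_Y(QD_0),W(Z_Q))=0$.

By Lemma \ref{torsion}(iii), the form $\Phi_{qQ}$ then vanishes on $H^0(N'L-QB_0-Z_Q)$. So $G+\kappa\Gamma$ carries $\Phi$. We apply Proposition \ref{carry} and let $\kappa\to0$.

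(iii) Let $\cE'=\cE_Q/\cT'_Q$. By Lemma \ref{frob}, the image of
\begin{equation}\label{image}
H^0(\cE'(Qj'L))\lra H^0(Qj'L-QB_0)
\end{equation}
has dimension at least $Q^2\dim J_j$. As $tL-B$ is nef, this gives $2\iota\le(tL-B)^2\le y^2$.

By Lemma \ref{pull} and $H^2(\cT'_Q(Qj'L))=0$ we have $H^1(\cE'(Qj'L))=0$. With Lemma \ref{torsion}(ii) we obtain
$$ Q^2\dim J_j\le\chi\big((F_Q^*\cV)(Qj'L)\big)+\chi\big(W(C_Q+Qj'L)\big)-\chi\big(W(Qj'L)\big). $$
We apply Riemann--Roch and let $Q\to\infty$. The result is
\begin{align*}
2\iota&\le(tL-B)^2+(tL+D)^2+C^2-2c(1-t)\\
&=y^2+w^2+c^2-2c(1-t)-\big(\|B\|^2+\|D\|^2+\|C\|^2\big).
\end{align*}
Modulo $L$ we have $Z\equiv D-C-P$ and $G\equiv B+D-P$. Expanding both sides, one checks the identity
$$ 2\big(\|B\|^2+\|D\|^2+\|C\|^2\big)=\|G\|^2+4\langle P,Z\rangle+\|B-D+P\|^2+2\|C+P\|^2 . $$
Since $P\cdot Z=0$, we have $\langle P,Z\rangle=\nu(1-t-w-c-\nu)$. This proves $2\iota\le\Psi$.

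(v) By Lemma \ref{torsion}(i), $\Phi_{qQ}$ vanishes on the image of $H^0(\cE'(N'L))$. So the image of $H^0(\cE'(mL))$ lies in $I_{qQ}$ for all $m$.

Let $H\in|L|$ be a general curve. A globally generated bundle of rank two on $H$ has at most $\deg+2$ independent sections. So for $m\le Qj'$ we have
$$ h^0(\cE'(mL)|_H)\le d_Q:=Qqae\lambda+(C_Q.L)+2 . $$
Hence multiplication by a power of the equation of $H$ embeds $H^0(\cE'(mL))$ in $H^0(\cE'(Qj'L))$ with codimension at most $(Qj'-m)d_Q$. Comparing with \eqref{image}, we find
$$ \dim(I_{qQ})_m\geq Q^2\dim J_j-(Qj'-m)d_Q . $$
We divide by $e(Qqa)^2$ and let $Q\to\infty$.
\qed

\section{The lower bound in the graded case}

We first show that the limiting form of the conditions in Proposition \ref{numbers} bounds $\iota$.

\begin{lemma}\label{ineq}
Let $0\le u\le1/6$ and $t=1/3+u$. Let $y,\lambda,c,\nu,n\geq0$, and define $w$, $\delta$ and $\Psi$ as in Proposition \ref{numbers}. Suppose that
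\begin{gather*}
c+\nu\le t-y,\qquad 3u-c\le\lambda\le3u,\\
\delta+2n\le3(\delta+n)^2,\qquad\delta+n\geq1/3 .
\end{gather*}
Then $\min(y^2,\Psi)\le3u^2$.
\end{lemma}
\proof
Assume that $y>\sqrt3\,u$. Put $x=y-u$, $\mu=c+\nu$ and $v=(x-\mu)_+$. Then $x>(\sqrt3-1)u$, $\mu\le1/3-x$ and $\delta=1/3-(x-\mu)$. If $v>0$, the last two hypotheses say that $3(n-v)^2\geq v$ and $n\geq v$. So in every case
\begin{equation}\label{n}
n\geq v+\sqrt{v/3}.
\end{equation}

We have $w_0\le w\le w_0+c$ with $w_0=x-2u$. The expression \eqref{psi} is convex in $w$. Evaluating it at the two endpoints, we get
$$ \Psi\le y^2+w_0^2-2\mu\kappa-\tfrac12n^2,\qquad\text{where }\ \kappa=1-t-(w_0)_+-\mu . $$
Here $\kappa\geq1/3+x-u-(x-2u)_+$ and $y^2+w_0^2=2x^2-2ux+5u^2$. It therefore suffices to prove
\begin{equation}\label{goal}
\tfrac12n^2+2\mu\kappa\geq2x^2+2u(u-x).
\end{equation}

\emph{Case 1: $x\geq u$.} Then $\kappa\geq1/3$, and it is enough to show that $\frac12n^2+\frac23\mu\geq2x^2$. If $v=0$, this follows from $\mu\geq x$ and $x\le1/3$.

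Otherwise write $v=3z^2$ with $0<z\le1/3$. Then $x=v+\mu$ and $0\le\mu\le1/6-v/2$. The function
$$ \mu\longmapsto\tfrac12(3z^2+z)^2+\tfrac23\mu-2(3z^2+\mu)^2 $$
is concave. It is non-negative at $\mu=0$ because $z\geq3z^2$. At $\mu=1/6-v/2$ its value is $(1-3z)^2(1+6z)/18\geq0$. By \eqref{n} this settles the case.

\emph{Case 2: $x<u$.} Then $\kappa\geq1/3+x-u\geq u+x$. From \eqref{n}, $1/3\geq2u$ and $v\le u$ we get
$$ \tfrac12n^2\geq\tfrac12v^2+uv+v\sqrt{2uv}\geq uv+\tfrac74v^2 . $$
Since $\mu\geq x-v$, the left side of \eqref{goal} is at least
$$ \tfrac74v^2-(u+2x)v+2x(u+x)\geq2x(u+x)-\tfrac17(u+2x)^2 . $$
This exceeds the right side of \eqref{goal} by $(24ux-15u^2-4x^2)/7$. That expression is concave in $x$ and positive at $x=0.72\,u$ and at $x=u$. As $\sqrt3-1>0.72$, we are done.
\qed

\begin{theorem}\label{density}
For every $\eta>0$ there is an $\varepsilon>0$, depending only on $\eta$, with the following property. Let $(R,\Delta)$ be as in section 1, of any positive characteristic, and suppose that $\Fvol(R,\Delta)\geq(1-\varepsilon)V$. Then $f\geq\beta-\eta$ on $[0,1]$, and consequently
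$$ s(R,\Delta)\geq\Big(\frac1{27}-\eta\Big)V . $$
\end{theorem}
\proof
The second claim follows from the first by Proposition \ref{limit}. Suppose that for arbitrarily small $\varepsilon$ there is a pair with \eqref{hyp} and $\max(\beta-f)>\eta$. We fix such a pair, with $\varepsilon$ small in terms of $\eta$.

\emph{Step 1: the point $t_0$.} By Corollary \ref{alpha} we have $\beta-f=i\le\theta-1$ on $[0,1/3]$. Let $t_0$ be a point of $[1/3,1/2]$ at which
$$ \beta(t)-f(t)+\varepsilon(1-t)^2=i(t)-\tfrac32\big(t-\tfrac13\big)^2+\varepsilon(1-t)^2 $$
is maximal. By symmetry this maximum exceeds $\eta$. So $t_0>1/3$ and
\begin{equation}\label{excess}
i(t_0)\geq\tfrac32\big(t_0-\tfrac13\big)^2+\eta-\varepsilon>0 .
\end{equation}
By continuity, $i$ is positive at some $t_1<t_0$. By Lemma \ref{trunc}(ii), for large $q$ the function $m\mapsto\dim J_m$ is convex in the range $m\le(1-t_1)qa-a$. So $i$ is convex on $[0,1-t_1]$.

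It follows that $\beta-f+\frac32(t-\frac12)^2$ is convex near $1/2$. Being symmetric, it has a local minimum there. Since $\varepsilon(1-t)^2$ has negative derivative at $1/2$, we conclude that $t_0<1/2$.

Put $\sigma=3(t_0-\frac13)+2\varepsilon(1-t_0)$. For small $|h|$ we have
\begin{equation}\label{touch}
i(t_0)+\sigma h\le i(t_0+h)\le i(t_0)+\sigma h+\big(\tfrac32-\varepsilon\big)h^2 .
\end{equation}
The upper bound holds by maximality. The lower bound then holds by convexity.

\emph{Step 2: the degree $j$.} Fix a small $h>0$, and put $m_0=\lfloor t_0qa\rfloor$ and $l_0=\lfloor hqa\rfloor$. By \eqref{touch}, for large $q$ we have
\begin{align*}
\sum_{|l|<l_0}(l_0-|l|)\,\rho_{m_0+l+1}&=\dim J_{m_0+l_0}-2\dim J_{m_0}+\dim J_{m_0-l_0}\\
&\le(3-\varepsilon)\,e\,l_0^2 .
\end{align*}
The same estimate holds with the indices lowered by one. The weights $l_0-|l|$ have sum $l_0^2$, and the $\rho_m$ in this range are non-negative. So the indices $m=m_0+l+1$ with $\rho_m<3e$ have total weight at least $\varepsilon l_0^2/3$. Those with $\rho_{m-1}>10e/\varepsilon$ have smaller total weight.

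Hence there is a $j$ with $|j-m_0|\le l_0$, $\rho_{j+2}<3e$ and $\rho_{j+1}+\rho_{j+2}\le b$, where $b$ is independent of $q$. For $h$ small and $q$ large, Propositions \ref{sheaf} and \ref{numbers} apply. They give numbers $t,\iota,y,\lambda,c,\nu,n$.

\emph{Step 3: the slope.} We write $o(1)$ for terms which tend to zero as $q\to\infty$ with $h$ fixed. We have $|t-t_0|\le h+o(1)$ and $\iota\geq i(t_0)-\sigma h-o(1)$. Proposition \ref{numbers}(iv), convexity and \eqref{touch} give
$$ \lambda\le\frac{i(t_0+2h)-i(t_0+h)}h+o(1)\le\sigma+6h+o(1). $$
Proposition \ref{numbers}(v) with $t'=t_0-\sqrt h$, together with \eqref{touch}, gives
$$ (\lambda+c)\big(\sqrt h+h+o(1)\big)\geq\sigma\sqrt h-\sigma h-\tfrac32h-o(1). $$
We choose first $h$ small and then $q$ large. Using \eqref{excess}, we obtain numbers which satisfy (i)--(iii) of Proposition \ref{numbers} and
\begin{gather*}
|t-t_0|\le\varepsilon,\qquad \sigma-c-\varepsilon\le\lambda\le\sigma+\varepsilon,\\
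\iota\geq\tfrac32\big(t_0-\tfrac13\big)^2+\eta-2\varepsilon .
\end{gather*}

\emph{Step 4: the limit.} These numbers are bounded independently of $\varepsilon$ and of the pair. Indeed $y,c,\nu\le1/2$ and $\lambda\le1$, and then $n$ and $\iota$ are bounded by $0\le2\iota\le\Psi$. Let $\varepsilon\to0$ and pass to a convergent subsequence. The limit satisfies the hypotheses of Lemma \ref{ineq}, and it has $\min(y^2,\Psi)\geq3u^2+2\eta$. This is a contradiction.
\qed

\begin{corollary}
Let $(R,\Delta)$ be as in section 1, and suppose that $\Fvol(R,\Delta)=V$. Then $f\geq\beta$ and $s(R,\Delta)\geq\Fvol(R,\Delta)/27$.
\end{corollary}
\proof
Theorem \ref{density} applies for every $\eta>0$.
\qed

\section{Threefold singularities}

Now let $x\in(X,\Delta)$ be a complex klt singularity, where $X$ is affine, $\Delta$ is an effective $\QQ$-divisor and $K_X+\Delta$ is $\QQ$-Cartier. Choose a model over a finitely generated $\mathbb Z$-algebra $\Lambda\subset\mathbb C$, in which $x$ becomes a section. For a closed point $\fp\in\Spec\Lambda$, let $(R_\fp,\Delta_\fp)$ be the local pair at this section on the geometric fiber. We say that a statement holds \emph{for general $\fp$} if it holds for all closed points of a dense open subset. By Chevalley's theorem we may enlarge $\Lambda$ when proving such a statement.

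We use two known theorems. To state the first, let $E$ be a Koll\'ar component over $x$. The extended Rees algebra of $\ord_E$ defines a normal $\QQ$-Gorenstein family of pairs over $\mathbb A^1$ with a section. Outside $0$ it is the product with $x\in(X,\Delta)$. Its special fiber is a klt cone $o\in(X_0,\Delta_0)$, where $X_0$ is the spectrum of the associated graded ring. The degree valuation on this cone has the same log discrepancy and volume as $\ord_E$. See \cite{LX20,LWX}.

\begin{theorem}[Stable degeneration \cite{Bl,LX18,Xu,XZ}]\label{stable}
For every $\varepsilon>0$ there is a Koll\'ar component $E$ over $x$ such that
$$ \nvol(o,X_0,\Delta_0)=\nvol(x,X,\Delta)\geq(1-\varepsilon)\,\nvol(\ord_E). $$
\end{theorem}

Here $E$ is a rational approximation of the quasi-monomial minimizing valuation. It is chosen so close that both have the same associated graded ring, which is that of a K-semistable log Fano cone.

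\begin{theorem}[{Trung--Truong \cite[Theorem A]{TT}}]\label{tt}
Let $\varepsilon>0$. For general $\fp$ the pair $(R_\fp,\Delta_\fp)$ is strongly $F$-regular and
$$ |\Fvol(R_\fp,\Delta_\fp)-\nvol(x,X,\Delta)|<\varepsilon . $$
\end{theorem}

We also need the following standard consequence of $F$-adjunction.

\begin{lemma}\label{degen}
Let $(R,\Delta_R)$ be the reduction at $\fp$ of the cone $(X_0,\Delta_0)$ attached to a Koll\'ar component. For general $\fp$ we have $s(R_\fp,\Delta_\fp)\geq s(R,\Delta_R)$.
\end{lemma}
\proof
We spread out the family over $\mathbb A^1$. For general $\fp$ we get a normal pair $(\mathcal R,\mathcal D)$ of index prime to $p$. The ring $\mathcal R=\bigoplus_l\fa_lT^{-l}$ is the extended Rees algebra of a filtration, and the pair restricts to $(R,\Delta_R)$ on $T=0$. Let $q$ be such that $(q-1)(K_{\mathcal R}+\mathcal D)$ is Cartier.

Suppose that the class $z_0\in R_l$ of an element $z\in\fa_l$ is not in $I_q(R)$. Then some map $F_{q*}R((q-1)\Delta_R)\to R$ sends $z_0$ to $1$. By $F$-adjunction \cite{Sch} along the normal Cartier divisor $T=0$, this map lifts near the vertex to a map $\psi:F_{q*}\mathcal R((q-1)\mathcal D)\to\mathcal R$. The element $\psi(zT^{-l})$ is a unit at the vertex, and hence at a general point of the section. There the family is a product, so $z\notin I_q(R_\fp)$.

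Thus the initial ideal of $I_q(R_\fp)$ is contained in $I_q(R)$. This gives $\ell(R_\fp/I_q(R_\fp))\geq\ell(R/I_q(R))$, and we let $q\to\infty$.
\qed

\begin{theorem}\label{main}
Let $x\in(X,\Delta)$ be a three-dimensional complex klt singularity with rational boundary, and let $\eta>0$. Then for general $\fp$,
$$ s(R_\fp,\Delta_\fp)\geq\Big(\frac1{27}-\eta\Big)\,\nvol(x,X,\Delta). $$
In particular, if the singularity and its model are defined over a number field, then
$$ \liminf_{p\to\infty}\,s(R_\fp,\Delta_\fp)\geq\frac{\nvol(x,X,\Delta)}{27}, $$
where $p$ is the residue characteristic of $\fp$.
\end{theorem}
\proof
We may assume that $\eta<1/27$. Let $\varepsilon$ be given by Theorem \ref{density}. Apply Theorem \ref{stable} with $\varepsilon/2$, and put $V=\nvol(\ord_E)$. Then $V\geq\nvol(x,X,\Delta)$.

Choose $r$ such that the $r$-th Veronese subring of the coordinate ring of $X_0$ is standard graded. Divide all degrees by $r$ and put $a=A_{X,\Delta}(E)/r$. Choose $m$ such that $m(K_{X_0}+\Delta_0)$ is Cartier and $ma\in\NN$. The module of this divisor is generated by a homogeneous pluricanonical form. Its degree is $ma$, since the log discrepancy of the degree valuation is the weight of this generator divided by $m$ \cite{LX18}.

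These data and the Hilbert function are preserved in the reduction $(R,\Delta_R)$ at a general $\fp$. Take a power $q_0>1$ of $p$ with $q_0\equiv1\pmod m$. By duality,
$$ \Hom\big(F_{q_0*}R((q_0-1)\Delta_R),R\big)\cong F_{q_0*}R\big((1-q_0)(K_R+\Delta_R)\big). $$
So this module has a generator $\Phi$ of the degree required in section 1. The number $rea^3$ of that section equals $V$.

We apply Theorem \ref{tt} to the cone. For general $\fp$ the pair $(R,\Delta_R)$ is strongly $F$-regular and $\Fvol(R,\Delta_R)\geq(1-\varepsilon)V$. Lemma \ref{degen} and Theorem \ref{density} now give
$$ s(R_\fp,\Delta_\fp)\geq s(R,\Delta_R)\geq\Big(\frac1{27}-\eta\Big)V . $$
Over a number field, a dense open subset of $\Spec\Lambda$ omits only finitely many primes. This gives the last claim.
\qed

\begin{corollary}
Let $(Y,\Delta_Y)$ be a K-semistable log del Pezzo pair with rational boundary, defined over a number field. Let $m(K_Y+\Delta_Y)$ be Cartier, and let $(R_\fp,\Delta_\fp)$ be the reductions of the cone over $(Y,\Delta_Y)$ with respect to $-m(K_Y+\Delta_Y)$. Then
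$$ \frac{(K_Y+\Delta_Y)^2}{27\,m}\le\liminf_{p\to\infty}s(R_\fp,\Delta_\fp)\le\limsup_{p\to\infty}s(R_\fp,\Delta_\fp)\le\frac{(K_Y+\Delta_Y)^2}{24\,m}. $$
\end{corollary}
\proof
By K-semistability the degree valuation minimizes the normalized volume \cite{Li17,LX20}, and its value is $(K_Y+\Delta_Y)^2/m$. So the lower bound is Theorem \ref{main}. The upper bound is the symmetry argument of Pande \cite{Pa}: by Proposition \ref{limit} we have $f(t)\le\frac12\min(t,1-t)^2$, and this function has integral $1/24$.
\qed

\begin{remark}
The constant $27$ cannot be improved, since equality holds for every three-dimensional quotient singularity. The restriction to dimension three enters twice. In section 3 the second difference of the Hilbert function is the rank of a module of projective dimension one. In section 4 we use the Zariski decomposition and the Hodge index theorem on the surface $Y$.
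\end{remark}

\begin{thebibliography}{99}

\bibitem{BGM} A. Bigatti, A. V. Geramita and J. Migliore, \emph{Geometric consequences of extremal behavior in a theorem of Macaulay}, Trans. Amer. Math. Soc. 346 (1994).

\bibitem{BST} M. Blickle, K. Schwede and K. Tucker, \emph{$F$-signature of pairs and the asymptotic behavior of Frobenius splittings}, Adv. Math. 231 (2012).

\bibitem{Bl} H. Blum, \emph{Existence of valuations with smallest normalized volume}, Compos. Math. 154 (2018).

\bibitem{CST} J. Carvajal-Rojas, K. Schwede and K. Tucker, \emph{Fundamental groups of $F$-regular singularities via $F$-signature}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).

\bibitem{Cu} S. D. Cutkosky, \emph{Asymptotic multiplicities of graded families of ideals and linear series}, Adv. Math. 264 (2014).

\bibitem{IK} A. Iarrobino and V. Kanev, \emph{Power sums, Gorenstein algebras, and determinantal loci}, Lecture Notes in Math. 1721, Springer, 1999.

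\bibitem{LR} M. Lahoz and A. Rojas, \emph{Chern degree functions}, Commun. Contemp. Math. 25 (2023).

\bibitem{Li17} C. Li, \emph{K-semistability is equivariant volume minimization}, Duke Math. J. 166 (2017).

\bibitem{Li18} C. Li, \emph{Minimizing normalized volumes of valuations}, Math. Z. 289 (2018).

\bibitem{LLX} C. Li, Y. Liu and C. Xu, \emph{A guided tour to normalized volume}, in: Geometric analysis, Progr. Math. 333, Birkh\"auser, 2020.

\bibitem{LWX} C. Li, X. Wang and C. Xu, \emph{Algebraicity of the metric tangent cones and equivariant K-stability}, J. Amer. Math. Soc. 34 (2021).

\bibitem{LX18} C. Li and C. Xu, \emph{Stability of valuations: higher rational rank}, Peking Math. J. 1 (2018).

\bibitem{LX20} C. Li and C. Xu, \emph{Stability of valuations and Koll\'ar components}, J. Eur. Math. Soc. 22 (2020).

\bibitem{LP} Y. Liu and S. Pande, \emph{On positivity of the limit $F$-signature}, arXiv:2605.16636.

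\bibitem{Na} N. Nakayama, \emph{Zariski-decomposition and abundance}, MSJ Memoirs 14, 2004.

\bibitem{Pa} S. Pande, \emph{A Frobenius version of Tian's alpha-invariant}, preprint, 2023.

\bibitem{Sch} K. Schwede, \emph{$F$-adjunction}, Algebra Number Theory 3 (2009).

\bibitem{Sm} K. E. Smith, \emph{$F$-rational rings have rational singularities}, Amer. J. Math. 119 (1997).

\bibitem{Tr} V. Trivedi, \emph{Hilbert--Kunz density function and Hilbert--Kunz multiplicity}, Trans. Amer. Math. Soc. 370 (2018).

\bibitem{TT} T. N. Trung and H. L. Truong, \emph{Normalized volumes and reduction modulo primes}, arXiv:2612.24832.

\bibitem{Xu} C. Xu, \emph{A minimizing valuation is quasi-monomial}, Ann. of Math. 191 (2020).

\bibitem{XZ} C. Xu and Z. Zhuang, \emph{Stable degenerations of singularities}, J. Amer. Math. Soc. 38 (2025).

\bibitem{Zh} Z. Zhuang, \emph{Stability of klt singularities}, preprint version, 2023.

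\end{thebibliography}

\end{document}
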